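\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Diff}{Diff}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assertion}[theorem]{Assertion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Minimal and CMC foliations of\\ negatively curved three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

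\begin{document}
\maketitle

\begin{abstract}
We prove that closed three-manifolds of negative sectional curvature can be foliated by closed minimal surfaces. In fact, a closed oriented three-manifold that fibers over the circle has a negatively curved metric with minimal fibers if and only if the monodromy is pseudo-Anosov. In that case every smooth function that changes sign is also the mean curvature function of the fibration for some negatively curved metric. The metrics are built from Weil--Petersson geodesics, without using the hyperbolization theorem. We also extend the construction to bases of higher dimension, and obtain surface-by-free groups of every rank that are fundamental groups of compact negatively curved four-manifolds with convex boundary, and hence are CAT$(-1)$ groups.
\end{abstract}

\section{Introduction.}

This paper concerns the mean curvature of smooth, transversely oriented foliations $\cF$ by surfaces of a closed Riemannian three-manifold $X$ whose sectional curvature is negative. If $N$ is the positive unit normal field of $\cF$, then the \emph{mean curvature function} $H_\cF$ is defined by
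\begin{equation}\label{eq:H}
2H_\cF=-\dv N .
\end{equation}
We call $\cF$ \emph{minimal} if $H_\cF=0$, and a \emph{CMC foliation} if $H_\cF$ is constant on each leaf. All manifolds, maps and metrics are of class $C^\infty$.

When the metric is unrestricted, the existence theory is complete. Sullivan~\cite{sul} characterized the foliations that are minimal for some metric, and Meeks and P\'erez~\cite{mp} proved that every closed three-manifold has a metric with a non-minimal CMC foliation. Much less is known under a curvature condition. It is an old problem whether a closed hyperbolic three-manifold can be foliated by minimal surfaces; see \cite{cal,ww}. Anderson~\cite{and} conjectured that such a manifold contains no one-parameter family of closed minimal surfaces. The results we know of all point towards non-existence. Hass~\cite{hass} and Huang and Wang~\cite{hw} exhibited fibered hyperbolic manifolds with no minimal fibration, and Wolf and Wu~\cite{ww} excluded the families whose normal speed is determined locally by the geometry of the leaves. To our knowledge the problem has also been open in variable curvature:
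\begin{quote}
\emph{Can a closed three-manifold of negative sectional curvature be foliated by minimal surfaces?}
\end{quote}
The next theorem, applied with $f=0$, answers this question affirmatively and determines exactly which fibrations occur.

\begin{theorem}[Existence Theorem in Negative Curvature]\label{main}
Let $X$ be a closed, connected, oriented three-manifold, let $\cF$ be the foliation by the fibers of a fibration of $X$ over the circle with connected fiber $S$, and let $f\in C^\infty(X)$. Then $X$ has a metric of negative sectional curvature with $H_\cF=f$ if and only if the following two conditions hold:
\begin{enumerate}
\item $S$ has genus at least two and the monodromy is pseudo-Anosov.
\item Either $f$ vanishes identically or it takes both signs.
\end{enumerate}
When $f=0$, the metric can be chosen so that every leaf has Gaussian curvature $-1$ and has least area in its homology class.
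\end{theorem}

Combined with the work of Agol~\cite{agol}, the theorem and its proof give the following.

\begin{corollary}\label{cor:cover}
Every closed hyperbolic three-manifold has a finite cover on which each of the following exists, for a suitable metric of negative sectional curvature: a foliation by closed minimal surfaces; a non-minimal CMC foliation; a minimal foliation all of whose leaves are dense.
\end{corollary}

Condition~1 is the hypothesis of Thurston's hyperbolization theorem for fibered manifolds~\cite{thu}. Condition~2 is Walczak's criterion~\cite{wal} for prescribing the mean curvature of a fibration when the metric is unrestricted. Thus negative curvature and prescribed mean curvature can be achieved together whenever each can be achieved separately.

Two ideas enter the proof. The first is the one that drives the construction of Meeks and P\'erez~\cite{mp}, and which goes back to Rummler~\cite{rum}, Sullivan~\cite{sul} and Oshikiri~\cite{osh}. One fixes the foliation and builds the metric afterwards from a two-form $\omega$, which supplies the area form of the leaves and whose kernel is declared normal to them. The mean curvature is then read off from $d\omega$. If $\omega$ is closed, the leaves are minimal \emph{whatever conformal structures they are given and whatever length is assigned to the normal direction}. We spend these two free choices on the curvature.

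The second idea tells us how to choose. We move the conformal structure along the Weil--Petersson axis of the monodromy, whose existence is due to Daskalopoulos and Wentworth~\cite{dw} and to Wolpert~\cite{wol3}. This gives a path $h_t$ of hyperbolic metrics on $S$ with a common area form, and our metric is
\begin{equation}\label{eq:metric}
g_L=(L^2+w)\,dt^2+h_t,\qquad\text{where}\quad (2-\Delta_{h_t})\,w=\tfrac12|\dot h_t|^2
\end{equation}
and $L$ is a large constant. The term $w$ cancels the indefinite part of the curvature of the planes containing the normal direction. What remains is $-w/(2L^2)$ to leading order, and $w>0$ by the maximum principle.

The function $w$ is classical. It occurs in the curvature of the Weil--Petersson metric and in Wolf's formula for the Hessian of length~\cite{wolf}. Up to normalization, $h+w$ is the symmetric tensor associated to the curvature form of the relative canonical bundle of the Teichm\"uller curve, see Wolpert~\cite{wol1} and Schumacher~\cite{sch}. The closest earlier results that we know are Wolpert's convexity of length functions along Weil--Petersson geodesics~\cite{wol2}, and the metrics of negative holomorphic bisectional curvature on Kodaira surfaces of To and Yeung~\cite{ty}. Neither gives the sign of the sectional curvature of the total space.

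The paper is organized as follows. Section~\ref{sec2} collects the facts from Teichm\"uller theory that we quote, together with the recipe that produces a metric from a two-form. In Section~\ref{sec3} we derive the geodesic equation in the form that we need and compute the curvature of~\eqref{eq:metric}. Section~\ref{sec4} contains the proofs of Theorem~\ref{main} and Corollary~\ref{cor:cover}. In Section~\ref{sec5} we replace the circle by a base of any dimension and prove Theorem~\ref{main2} below. For a closed oriented surface $S$ of genus at least two, we use the following notation:
\begin{itemize}
\item $\cT$ is the Teichm\"uller space of $S$, with its Weil--Petersson metric $G$.
\item $\pi\colon\cV\to\cT$ is the Teichm\"uller curve, a smooth bundle with fiber $S$.
\item $\Mod(S)$ is the mapping class group, which acts on $\cT$ and on $\cV$.
\end{itemize}

\begin{theorem}[Curvature Theorem for Surface Bundles]\label{main2}
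Let $Q$ be a torsion-free subgroup of $\Mod(S)$, let $B$ be a totally geodesic submanifold of $\cT/Q$, and let $Y\subset B$ be a compact smooth domain whose boundary is empty or strictly convex in $B$. Let $E\to Y$ be the restriction of the surface bundle $\cV/Q\to\cT/Q$. Then $E$ has a metric of negative sectional curvature for which $\pa E$ is strictly convex and the fibers are minimal, except for those over an arbitrarily thin collar of $\pa Y$.
\end{theorem}

Mosher~\cite{mos} found the first word-hyperbolic groups of the form $\pi_1(S)\rtimes F_r$, with $F_r$ free of rank $r\ge2$. Manning, Mj and Sageev~\cite{mms} proved that certain groups of this form act geometrically on CAT$(0)$ cube complexes. We know of no earlier example that acts geometrically on a CAT$(-1)$ space.

\begin{corollary}\label{cor:cat}
For every $r\ge2$ there is a compact four-manifold with negative sectional curvature and strictly convex boundary whose fundamental group has the form $\pi_1(S)\rtimes F_r$, with $S$ closed of genus three. This group acts properly and cocompactly by isometries on a CAT$(-1)$ space.
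\end{corollary}

\begin{remark}
\begin{enumerate}[(i)]
\item We do not decide Anderson's conjecture, which concerns constant curvature. The sectional curvatures of $g_L$ range from about $-1$ to a negative quantity of order $L^{-2}$. What Theorem~\ref{main} shows is that the conjecture cannot follow from the sign of the curvature alone. The theorem applies in particular to the manifolds in~\cite{hass,hw}.
\item The proof of Theorem~\ref{main} does not use~\cite{thu}, so it gives a direct construction of a negatively curved metric on every pseudo-Anosov mapping torus.
\end{enumerate}
\end{remark}

\section{Preliminaries.}\label{sec2}

In this section and the next, $S$ is a closed oriented surface of genus at least two. Let $\cM$ be the space of metrics of curvature $-1$ on $S$, so that $\cT=\cM/\Diff_0(S)$. For $h\in\cM$, the symbols $\nabla$, $\Delta=\tr\nabla^2$, $|\cdot|$ and $dA$ refer to $h$. For a symmetric two-tensor $k$ we put $(k^2)_{ij}=k_{il}h^{lm}k_{mj}$.

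\begin{definition}
A symmetric two-tensor $k$ on $(S,h)$ is a \emph{TT tensor} if $\tr k=0$ and $\dv k=0$. Since $\dim S=2$, such a tensor satisfies
\begin{equation}\label{eq:TT}
k^2=\tfrac12|k|^2h,\qquad \nabla_ik_{jl}=\nabla_jk_{il}.
\end{equation}
\end{definition}

We will use the following known results.

\begin{enumerate}[(T1)]
\item (See Tromba~\cite{tro}.) The map $\cM\to\cT$ is a principal $\Diff_0(S)$-bundle. The tangent space to $\cM$ at $h$ is the $L^2$-orthogonal sum of the space of TT tensors and the tangent space to the orbit. Hence each $v\in T_{[h]}\cT$ is represented by a unique TT tensor $k_v$, and we normalize the Weil--Petersson metric by $G(v,v)=\int_S|k_v|^2dA$. A smooth path in $\cT$ has a unique \emph{horizontal lift} $h_t$ through a given point, that is, a lift for which every $\dot h_t$ is a TT tensor.
\item (Tromba~\cite{tro}, Wolpert~\cite{wol1,wol2}.) The metric $G$ is invariant under $\Mod(S)$ and has negative sectional curvature. Any two points of $\cT$ are joined by a unique geodesic.
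\item (Daskalopoulos and Wentworth~\cite{dw}, Wolpert~\cite{wol3}.) A pseudo-Anosov mapping class leaves invariant a unique complete geodesic of $\cT$, called its \emph{axis}, and acts on it by a non-trivial translation.
\end{enumerate}

The Teichm\"uller curve is $\cV=(\cM\times S)/\Diff_0(S)$. Each of its fibers carries a hyperbolic metric, which we denote by $h$. Horizontal lifts define a connection on $\cV$: parallel transport along a path of $\cT$ identifies the fibers over it with the surfaces $(S,h_t)$.

\begin{definition}\label{def:w}
For $v,v'\in T_y\cT$, let $w(v,v')$ be the unique function on the fiber $\pi^{-1}(y)$ such that
\begin{equation}\label{eq:w}
(2-\Delta)\,w(v,v')=\tfrac12\langle k_v,k_{v'}\rangle .
\end{equation}
\end{definition}

Since $2-\Delta$ is an invertible elliptic operator depending smoothly on $y$, this defines a smooth field of symmetric bilinear forms on $\pi^*T\cT$. By the strong maximum principle,
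\begin{equation}\label{eq:wpos}
w(v,v)>0\quad\text{at every point of the fiber, if } v\neq0 .
\end{equation}
The action of $\Mod(S)$ on $\cV$ preserves $h$, $w$ and the connection.

The last lemma of this section is a perturbative form of the construction in~\cite{osh} and~\cite[Section~3]{mp}.

\begin{lemma}\label{lem:forms}
Let $(X,g_0)$ be a closed, connected, oriented three-manifold with volume form $dV$. Let $\cF_s$ be a smooth one-parameter family of transversely oriented foliations by surfaces, with $\cF_0$ minimal for $g_0$. Let $f\in C^\infty(X)$ satisfy $\int_Xf\,dV=0$. Then for small $|s|$ there are metrics $g_s$, depending smoothly on $s$ and equal to $g_0$ at $s=0$, for which $H_{\cF_s}=sf$.
\end{lemma}

\begin{proof}
Let $N$ be the unit normal of $\cF_0$. The form $\omega_0=\iota_NdV$ is closed by~\eqref{eq:H}. Choose a two-form $\beta$ with $d\beta=-2f\,dV$, and put $\omega_s=\omega_0+s\beta$. For small $|s|$ this form is positive on the leaves of $\cF_s$. Hence the vector field $N_s$ defined by $\iota_{N_s}dV=\omega_s$ is positively transverse to them.

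Define $g_s$ by declaring $N_s$ to be a unit normal to $\cF_s$, and by giving each leaf the metric that is conformal to the restriction of $g_0$ and has area form $\omega_s$. At $s=0$ we recover $g_0$. For $e_1,e_2$ tangent to a leaf, the volume form of $g_s$ takes the value $\omega_s(e_1,e_2)=dV(N_s,e_1,e_2)$ on $(N_s,e_1,e_2)$, so it equals $dV$. Therefore $(\dv N_s)\,dV=d\omega_s=-2sf\,dV$, as required.
\end{proof}

\section{Minimal foliations over Weil--Petersson geodesics.}\label{sec3}

Throughout this section $h=h_t$ is a horizontal lift of a non-constant geodesic of $(\cT,G)$, a dot denotes $\pa/\pa t$, and $k=\dot h$. We write $w=w_t$ for the solution of $(2-\Delta)w=\frac12|k|^2$, which is positive by~\eqref{eq:wpos}. Note that $dA$ is independent of $t$, because $\tr k=0$.

Equivalent forms of the next lemma are known, see~\cite{wolf,yam}. We include a proof because the exact constants matter.

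\begin{lemma}\label{lem:geod}
The path $h_t$ satisfies $\ddot h+\nabla^2w=\left(w+\frac14|k|^2\right)h$. Consequently,
\begin{equation}\label{eq:key}
-\tfrac12\ddot h+\tfrac14k^2-\tfrac12\nabla^2w=-\tfrac12\,w\,h .
\end{equation}
\end{lemma}

\begin{proof}
Put $q=\dot k+\nabla^2w-(w+\frac14|k|^2)h$. We first show that $q$ is a TT tensor. Differentiating $h^{ij}k_{ij}=0$ gives $\tr\dot k=|k|^2$, and so
\[
\tr q=\tfrac12|k|^2+\Delta w-2w=0 .
\]
By~\eqref{eq:TT}, the Christoffel symbols of $h$ vary according to $\dot\Gamma^m_{lj}=\frac12\nabla_jk^m_l$; in particular $h^{il}\dot\Gamma^m_{li}=0$. Differentiating $h^{il}\nabla_lk_{ij}=0$ and using~\eqref{eq:TT} again, we find
\[
(\dv\dot k)_j=k^{il}\nabla_lk_{ij}+h^{il}\dot\Gamma^m_{lj}k_{im}
=\tfrac12\nabla_j|k|^2+\tfrac14\nabla_j|k|^2 .
\]
In curvature $-1$ we have $\dv\nabla^2w=d\Delta w-dw$. Hence
\[
\dv q=d\left(\tfrac34|k|^2+\Delta w-w-w-\tfrac14|k|^2\right)=0 .
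\]

Next we use that the path projects to a geodesic. By (T1), the energy $\int\!\!\int_S|\dot h|^2dA\,dt$ of a path in $\cM$ is at least the energy of its projection to $\cT$, with equality for horizontal paths. Thus $h_t$ is a critical point of this energy for variations in $\cM$ with compact support in $t$. Take such a variation whose derivative $m=m_t$ consists of TT tensors. By~\eqref{eq:TT} we have $\langle m,k^2\rangle=0$, and the variation of $dA$ vanishes. Therefore
\[
\pa_s\big(|k|^2dA\big)=2\langle\dot m,k\rangle\,dA,\qquad
\pa_t\big(\langle m,k\rangle\,dA\big)=\big(\langle\dot m,k\rangle+\langle m,\dot k\rangle\big)\,dA ,
\]
where $s$ is the parameter of the variation. It follows that $\int\!\!\int_S\langle m,\dot k\rangle\,dA\,dt=0$.

Now take $m=\zeta(t)q$, where $\zeta\ge0$ has compact support. A TT tensor is $L^2$-orthogonal to Hessians and to function multiples of $h$, so we obtain $\int\!\!\int_S\zeta|q|^2dA\,dt=0$. Thus $q=0$. Equation~\eqref{eq:key} follows because $\frac14k^2=\frac18|k|^2h$.
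\end{proof}

For $L>0$, consider the metric $g_L=u^2dt^2+h_t$ of~\eqref{eq:metric}, where $u=\sqrt{L^2+w}$. The slices $S\times\{t\}$ have unit normal $N=u^{-1}\pa_t$. Their second fundamental form $A=\langle\nabla^{g_L}N,\cdot\rangle$ equals $k/(2u)$, which is trace-free, so \emph{every slice is minimal}. We denote the curvature tensor of $g_L$ by $R$, viewed as a symmetric bilinear form on bivectors, with the sign for which $R(\sigma,\sigma)$ is the sectional curvature when $\sigma$ is a unit simple bivector.

\begin{lemma}\label{lem:curv}
Let $e_1,e_2$ be an orthonormal basis of the tangent plane to a slice, and let $\eta$ be tangent to the slice. Then
\begin{align}
R(e_1\wedge e_2,e_1\wedge e_2)&=-1+\frac{|k|^2}{8u^2},\label{eq:gauss}\\
|R(e_1\wedge e_2,\eta\wedge N)|&\le\frac{|dw|\,|k|\,|\eta|}{4u^3},\label{eq:cod}\\
R(\eta\wedge N,\eta\wedge N)&=-\frac{w\,|\eta|^2}{2u^2}+\frac{\dot w\,k(\eta,\eta)+dw(\eta)^2}{4u^4},\label{eq:ric}
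\end{align}
where $dw$ is the differential of $w$ along the slice.
\end{lemma}

\begin{proof}
The first formula is the Gauss equation, since $\det A=-|k|^2/(8u^2)$. By the Codazzi equation, $R(e_1\wedge e_2,\eta\wedge N)$ equals $(\nabla_{e_1}A)(e_2,\eta)-(\nabla_{e_2}A)(e_1,\eta)$ up to sign. The derivatives of $k$ cancel by~\eqref{eq:TT}, and $d(u^{-1})=-dw/(2u^3)$. This gives~\eqref{eq:cod}.

For any metric of the form $u^2dt^2+h_t$, the quadratic form $\eta\mapsto R(\eta\wedge N,\eta\wedge N)$ is given by the tensor
\[
-u^{-1}\dot A+A^2-u^{-1}\nabla^2u .
\]
In our case
\[
\dot A=\frac{\ddot h}{2u}-\frac{\dot w\,k}{4u^3},\qquad
A^2=\frac{k^2}{4u^2},\qquad
\nabla^2u=\frac{\nabla^2w}{2u}-\frac{dw\otimes dw}{4u^3}.
\]
So this tensor equals
\[
\frac1{u^2}\left(-\tfrac12\ddot h+\tfrac14k^2-\tfrac12\nabla^2w\right)+\frac{\dot w\,k+dw\otimes dw}{4u^4},
\]
and~\eqref{eq:ric} follows from~\eqref{eq:key}.
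\end{proof}

\section{The proof of Theorem~\ref{main}.}\label{sec4}

We first check that the two conditions are necessary. Condition~2 holds because $\int_XH_\cF\,dV=0$, by~\eqref{eq:H} and the divergence theorem. If $X$ is negatively curved, then it is aspherical, and by Preissmann's theorem $\pi_1(X)$ contains no copy of $\Z^2$. Hence $S$ is neither a sphere nor a torus. If the monodromy were periodic or reducible, one of its powers would preserve the free homotopy class of an essential oriented curve in $S$, and this would produce a copy of $\Z^2$ in $\pi_1(X)$. So the monodromy is pseudo-Anosov, by the Nielsen--Thurston classification.

From now on we assume that conditions~1 and~2 hold.

\subsection{Producing the metric: the minimal case.}\label{sec4.1}

Let $h_t$, $t\in\R$, be a horizontal lift of the axis of the monodromy given by (T3), and let $\tau>0$ be the translation length. There is a diffeomorphism $\varphi$ of $S$, representing the monodromy or its inverse, with $\varphi^*h_\tau=h_0$. The paths $\varphi^*h_{t+\tau}$ and $h_t$ are horizontal lifts of the same geodesic and agree at $t=0$, so they coincide. It follows that $\varphi^*w_{t+\tau}=w_t$ as well. Thus
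\[
(x,t)\mapsto(\varphi(x),t+\tau)
\]
is an isometry of $(S\times\R,g_L)$. The quotient is a mapping torus of $\varphi$, so it is diffeomorphic to $X$ by a map that takes the slices to the leaves of $\cF$. In this way $g_L$ becomes a metric on $X$ for which the leaves of $\cF$ are minimal and have Gaussian curvature $-1$.

The functions $w$, $\dot w$, $|dw|$ and $|k|$ are independent of $L$ and are continuous on the compact manifold $X$, and $w>0$. Write an arbitrary bivector as $\sigma=\alpha\,e_1\wedge e_2+\eta\wedge N$. By Lemma~\ref{lem:curv} there are constants $c,C>0$ such that, for all large $L$,
\[
R(\sigma,\sigma)\le-\tfrac12\alpha^2+CL^{-3}|\alpha|\,|\eta|-cL^{-2}|\eta|^2 .
\]
The right-hand side is negative definite in $(|\alpha|,|\eta|)$ as soon as $C^2L^{-6}<2cL^{-2}$. Hence \emph{$g_L$ has negative sectional curvature for all large $L$}.

Finally, the form $\iota_NdV$ is closed, has comass one, and restricts to the area form on each leaf. By Stokes' theorem every leaf has least area in its homology class. This proves Theorem~\ref{main} when $f=0$.

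\subsection{Producing the metric: the general case.}\label{sec4.2}

Fix a metric $g_0=g_L$ of negative curvature as above, with volume form $dV$, and suppose that $f$ takes both signs. Let $\mathcal D$ be the group of diffeomorphisms of $X$ that are isotopic to the identity through diffeomorphisms taking leaves of $\cF$ to leaves.

\begin{assertion}\label{ass:mean}
There exists $\Phi\in\mathcal D$ with $\int_X(f\circ\Phi)\,dV=0$.
\end{assertion}

\begin{proof}
Identify the complement of one leaf with $S\times(0,1)$. Choose a small disk $D'\subset S$ and an interval $J'\subset(0,1)$ such that $f\ge\delta>0$ on $D'\times J'$. Choose a closed disk $D\subset S$ and a closed interval $J\subset(0,1)$ so large that
\[
\delta\,\mathrm{Vol}(D\times J)>\max|f|\cdot\mathrm{Vol}\big(X-(D\times J)\big).
\]
There is an isotopy $\rho_s$ of $S$ with $\rho_0=\mathrm{id}$ and $\rho_1(D)\subset D'$. There is also a compactly supported diffeomorphism $\lambda$ of $(0,1)$ with $\lambda(J)\subset J'$. Let $\zeta\colon(0,1)\to[0,1]$ have compact support and equal one on $J$. Then $\Phi_+(x,t)=(\rho_{\zeta(t)}(x),\lambda(t))$ extends by the identity to an element of $\mathcal D$. It maps $D\times J$ into $D'\times J'$, and so $\int_X(f\circ\Phi_+)\,dV>0$.

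In the same way we find $\Phi_-\in\mathcal D$ for which the integral is negative. The assertion follows by continuity along a path in $\mathcal D$ from $\Phi_-$ to $\Phi_+$.
\end{proof}

Apply Lemma~\ref{lem:forms} to the constant family $\cF_s=\cF$ and the function $f\circ\Phi$. For small $s>0$, the metric $g_s$ has negative curvature and $H_\cF=s\,f\circ\Phi$. The metric $s^2(\Phi^{-1})^*g_s$ then has negative curvature and $H_\cF=f$. This completes the proof of Theorem~\ref{main}.

\subsection{The proof of Corollary~\ref{cor:cover}.}

By~\cite{agol}, a closed hyperbolic three-manifold has an orientable finite cover $X$ that fibers over the circle and has first Betti number at least two. Since $X$ is negatively curved, condition~1 of Theorem~\ref{main} holds. The first two foliations are obtained by taking $f=0$, and by taking for $f$ the pullback of a function on the circle that changes sign.

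For the third, let $\theta$ be the pullback of the length form of the circle, and let $\theta'$ be a closed one-form whose class is not proportional to that of $\theta$. For small $|s|$, the kernel of $\theta+s\theta'$ defines a foliation $\cF_s$. By Lemma~\ref{lem:forms} with $f=0$, this foliation is minimal for a metric of negative curvature. For all but countably many $s$ the periods of $\theta+s\theta'$ are dense in $\R$, and then every leaf of $\cF_s$ is dense in $X$.

\section{The proof of the Curvature Theorem~\ref{main2}.}\label{sec5}

Two new issues arise when the base has dimension greater than one. The connection on $E$ need not be flat. Also, the boundary cannot be strictly convex if the fibers in it are minimal, so we will inflate the fibers near $\pa Y$. The group $Q$ acts freely on $\cT$, so $h$, $k_v$, $w$ and the connection descend to $\cV/Q$.

Given a smooth function $\psi$ on $B$, put $\wt h=e^{2\psi}h$ and $\wt w=e^{2\psi}w$. For $\ve>0$, define a metric $g^\ve$ on $E$ by making the vertical and horizontal spaces orthogonal, and by using $\wt h$ on the former and $\ve^{-2}G+\wt w$ on the latter. The derivative of $\wt h$ in the horizontal direction $v$ is
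\begin{equation}\label{eq:kt}
\wt k_v=e^{2\psi}\big(k_v+2\,d\psi(v)\,h\big).
\end{equation}
In particular, the fibers are minimal wherever $d\psi=0$. For a vector $v$ tangent to $B$ and a vertical vector $\eta$ with $h(\eta,\eta)=1$, set
\begin{equation}\label{eq:P}
P(v,\eta)=\tfrac12w(v,v)+\mathrm{Hess}\,\psi(v,v)+d\psi(v)^2+d\psi(v)\,k_v(\eta,\eta).
\end{equation}

\subsection{The choice of the function $\psi$.}

By~\eqref{eq:wpos} and compactness, there are $c_0,\kappa>0$ such that $\frac12w(v,v)\ge c_0|v|^2$ and $|k_v|\le\kappa|v|$ at every point of $E$. If $\pa Y$ is empty, we take $\psi=0$.

Otherwise, let $\varrho$ be the signed distance to $\pa Y$ in $B$, negative in the interior of $Y$. For any small $\delta>0$, this function is smooth and $\mathrm{Hess}\,\varrho\ge0$ on the collar $\{-\delta\le\varrho\le0\}$, by strict convexity. Put $\psi=\chi(\varrho)$, where $\chi=0$ on $(-\infty,-\delta]$ and
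\[
\chi'(\varrho)=\kappa\exp\left(\frac M\delta-\frac M{\varrho+\delta}\right)\ \text{ for }\varrho>-\delta,
\qquad M=\frac{\delta^2\kappa^3}{2c_0}.
\]
On the collar we have $0\le\chi'\le\kappa$, and hence $\chi''\ge M\delta^{-2}\chi'\ge\frac{\kappa^2}{2c_0}(\chi')^2$. Therefore, over all of $Y$,
\begin{equation}\label{eq:Ppos}
P(v,\eta)\ge c_0|v|^2+\frac{\kappa^2}{2c_0}\,d\psi(v)^2-\kappa\,|d\psi(v)|\,|v|\ge\frac{c_0}2|v|^2 .
\end{equation}
Moreover $\chi'(0)=\kappa$. By~\eqref{eq:kt}, $\wt k_\nu$ is positive definite over $\pa Y$, where $\nu$ is the outward unit normal.

\subsection{The expansion of the curvature tensor.}

Fix a point of $E$. Take normal coordinates $y^a$ on $B$ centered at its projection, and trivialize the bundle by parallel transport along the radial geodesics. On the central fiber take normal coordinates $x^i$ for $\wt h$, centered at the point. Indices $i,j,l$ will be vertical and indices $a,b,c,d$ horizontal.

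The horizontal lift of $\pa/\pa y^a$ has the form $\pa/\pa y^a+Z_a$, where $Z_a$ is vertical and $\sum_ay^aZ_a=0$. Hence each $Z_a$ vanishes over the $y^a$-axis, and in particular on the central fiber. In the coordinates $(x,z)$, where $z=y/\ve$, the components of $g^\ve$ are
\begin{equation}\label{eq:comp}
g_{ij}=\wt h_{ij},\qquad g_{ia}=-\ve\,\wt h_{ij}Z_a^j,\qquad
g_{ab}=G_{ab}+\ve^2\big(\wt w_{ab}+\wt h(Z_a,Z_b)\big),
\end{equation}
with the right-hand sides evaluated at $(x,\ve z)$. Below, $\pa_a$ means $\pa/\pa z^a$, all quantities are evaluated at the origin, and lengths are measured with the Euclidean metric of the coordinates $(x,z)$. By compactness, the error terms are uniform in the point and in the choice of normal coordinates.

\begin{lemma}\label{lem:exp}
Let $R$ and $R^B$ be the curvature tensors of $g^\ve$ and of $(B,G)$. As $\ve\to0$:
\begin{enumerate}
\item The purely vertical component is $R_{ijij}=-e^{-2\psi}+O(\ve^2)$, for $i\ne j$.
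\item The components with one or two horizontal indices are $O(\ve^2)$.
\item The components with three horizontal indices are $O(\ve^3)$.
\item $R_{abcd}=\ve^2R^B_{abcd}+O(\ve^4)$.
\item $R(v\wedge\eta,v\wedge\eta)=-\ve^2P(v,e^{\psi}\eta)+O(\ve^3)$, for unit horizontal $v$ and unit vertical $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the formula
\begin{align*}
R_{IJKL}={}&\tfrac12\big(\pa_J\pa_Kg_{IL}+\pa_I\pa_Lg_{JK}-\pa_I\pa_Kg_{JL}-\pa_J\pa_Lg_{IK}\big)\\
&+g^{UV}\big(\Gamma_{JK,U}\Gamma_{IL,V}-\Gamma_{JL,U}\Gamma_{IK,V}\big),
\end{align*}
in which capital indices are of either type. By~\eqref{eq:comp}, we have $g_{IJ}=\delta_{IJ}+O(\ve^2)$, and the Christoffel symbols of the first kind are
\begin{equation}\label{eq:chr}
\Gamma_{ij,l}=0,\qquad \Gamma_{ia,j}=-\Gamma_{ij,a}=\tfrac\ve2(\wt k_a)_{ij},
\end{equation}
while those with at least two horizontal indices are $O(\ve^2)$. Thus the quadratic terms in the formula are always $O(\ve^2)$. They are $O(\ve^3)$ in the components of item~3 and $O(\ve^4)$ in those of item~4. The second derivatives that involve a horizontal index are
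\begin{align*}
\pa_l\pa_ag_{ij}&=\ve\,\nabla_l(\wt k_a)_{ij}, & \pa_a\pa_bg_{ij}&=O(\ve^2), &&\\
\pa_j\pa_lg_{ia}&=0, & \pa_j\pa_bg_{ia}&=O(\ve^2), & \pa_b\pa_cg_{ia}&=O(\ve^3),\\
\pa_i\pa_jg_{ab}&=\ve^2\nabla_i\nabla_j\wt w_{ab}, & \pa_i\pa_cg_{ab}&=O(\ve^3), &
\pa_c\pa_dg_{ab}&=\ve^2\frac{\pa^2G_{ab}}{\pa y^c\pa y^d}+O(\ve^4).
\end{align*}
Items~1, 3 and~4 follow, as does the case of two horizontal indices in item~2. With one horizontal index, the term of order $\ve$ is a multiple of $\nabla_i(\wt k_a)_{jl}-\nabla_j(\wt k_a)_{il}$, which vanishes by~\eqref{eq:TT} and~\eqref{eq:kt}.

For item~5, rotate the coordinates so that $v=\pa_a$ and $\eta=\pa_i$. Since $Z_a$ vanishes over the $y^a$-axis, $\pa_i\pa_ag_{ia}=0$ (no summation). Letting a dot denote $\pa/\pa y^a$, we obtain
\[
R_{iaia}=\ve^2\Big(-\tfrac12\ddot{\wt h}+\tfrac14\,\wt k_a\,\wt h^{-1}\,\wt k_a-\tfrac12\nabla^2\wt w_{aa}\Big)(\eta,\eta)+O(\ve^3).
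\]
The $y^a$-axis is a Weil--Petersson geodesic because $B$ is totally geodesic, and in our trivialization $h$ is its horizontal lift. Writing $k=k_a$ and $w=w_{aa}$, we have
\[
\ddot{\wt h}=e^{2\psi}\big(\ddot h+4\dot\psi k+(2\ddot\psi+4\dot\psi^2)h\big),\qquad
\wt k_a\,\wt h^{-1}\,\wt k_a=e^{2\psi}\big(k^2+4\dot\psi k+4\dot\psi^2h\big).
\]
By~\eqref{eq:key}, the tensor in parentheses in the formula for $R_{iaia}$ equals
\[
-e^{2\psi}\big(\tfrac12w\,h+(\ddot\psi+\dot\psi^2)h+\dot\psi\,k\big).
\]
This is item~5.
\end{proof}

\subsection{Negativity of the curvature and convexity of the boundary.}

Consider a two-plane at our point. By diagonalizing the quadratic form given by the squared length of the vertical part, we can choose an orthonormal basis $v+\xi$, $v'+\eta$ of the plane with $v,v'$ horizontal, $\xi,\eta$ vertical, $\xi\perp\eta$ and $|\xi|\le|\eta|$. The corresponding bivector is
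\[
\sigma=\xi\wedge\eta+\xi\wedge v'+v\wedge\eta+v\wedge v'.
\]
By (T2) and the Gauss equation, $B$ has negative sectional curvature. Together with Lemma~\ref{lem:exp} and~\eqref{eq:Ppos}, this gives constants $c,C>0$, independent of the point, the plane and $\ve$, such that
\[
R(\sigma,\sigma)\le-c\,|\xi|^2|\eta|^2-c\,\ve^2\big(|v\wedge\eta|^2+|v\wedge v'|^2\big)+C\ve^2|\xi|+C\ve^3 .
\]
Note that $|v\wedge\eta|^2+|v\wedge v'|^2=|v\wedge(v'+\eta)|^2\ge(1-|\xi|)^2$. Fix $\delta_0\in(0,\frac12)$ with $C\delta_0<c/8$. Then, for $\ve\le1$,
\[
R(\sigma,\sigma)\le
\begin{cases}
-\frac c8\ve^2+C\ve^3 &\text{if }|\xi|\le\delta_0,\\[2pt]
-c\,\delta_0^4+2C\ve^2 &\text{if }|\xi|\ge\delta_0 .
\end{cases}
\]
Hence $g^\ve$ has negative sectional curvature for all small $\ve$.

Now let the point lie in $\pa E$. The defining function $\varrho\circ\pi$ of $\pa E$ is written in our coordinates as $\varrho(\ve z)$. By~\eqref{eq:chr}, its Hessian for $g^\ve$ has vertical block $\frac12\ve^2\,\wt k_\nu+O(\ve^3)$, horizontal block $\ve^2\,\mathrm{Hess}\,\varrho+O(\ve^3)$, and mixed block $O(\ve^3)$. The tangent space to $\pa E$ is the sum of the vertical space and $T\pa Y$. The form $\wt k_\nu$ is positive definite on the first summand, and $\mathrm{Hess}\,\varrho$ is positive definite on the second. So $\pa E$ is strictly convex for small $\ve$. Since $\psi$ vanishes outside the collar, the proof of Theorem~\ref{main2} is complete.

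\subsection{The proof of Corollary~\ref{cor:cat}.}

Let $S\to\R^2/\Z^2$ be the regular cover, branched over the origin, whose deck group $F$ is the quaternion group of order eight. The commutator of the two generators of $F$ has order two, so $S$ has genus three. The elements of a finite-index subgroup of $SL(2,\Z)$ lift to $S$. In this subgroup choose a free group of rank $r$ whose non-trivial elements are all hyperbolic matrices, for instance a Schottky group, and lift a set of free generators. Every non-trivial reduced word in these lifts is a lift of a hyperbolic matrix, and so it is pseudo-Anosov. Hence the lifts generate a free subgroup $Q\subset\Mod(S)$ of rank $r$, which normalizes $F$.

The fixed point set $\wt B\subset\cT$ of $F$ is totally geodesic and invariant under $Q$. It is a copy of the Teichm\"uller space of a torus with one marked point, so it is diffeomorphic to $\R^2$. It contains the axis of every non-trivial $\gamma\in Q$. Indeed, some power of $\gamma$ commutes with the finite group $F$. By the uniqueness in (T3), $F$ then acts on the axis by isometries of finite order that commute with a non-trivial translation, and such isometries are trivial.

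Thus $B=\wt B/Q$ is an orientable surface with fundamental group $F_r$, on which every non-trivial free homotopy class contains a closed geodesic. The surface $B$ is the interior of a compact surface with boundary; consider the closed geodesics homotopic to the boundary curves. They are distinct because $r\ge2$. If they were not simple and pairwise disjoint, they would form a monogon or a bigon~\cite{hs}. This would lift to $\wt B$ and contradict the uniqueness of geodesics in (T2). So these geodesics bound a compact subsurface of $B$ that is a deformation retract. Since $B$ is negatively curved, a small closed metric neighborhood $Y$ of this subsurface is a compact domain with smooth, strictly convex boundary.

By Theorem~\ref{main2}, the four-manifold $E\to Y$ has a metric of negative sectional curvature with strictly convex boundary. Its fundamental group is an extension of $F_r$ by $\pi_1(S)$, which splits because $F_r$ is free. After rescaling, the sectional curvature is at most $-1$. As the boundary is convex, $E$ is locally CAT$(-1)$, and so its universal cover is CAT$(-1)$ by the Cartan--Hadamard theorem~\cite[Theorem~II.4.1]{bh}. This proves Corollary~\ref{cor:cat}.

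\end{document}
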